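\documentclass[fleqn,reqno,11pt,a4paper]{amsart}
\usepackage[a4paper,margin=32mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\;\mathrm{d}}
\newcommand{\proofstep}[1]{\medskip\noindent\textit{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{On the three dimensions of a PI space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cheeger's conjecture, now a theorem, bounds the analytic dimension $d$ of a PI space by its Hausdorff dimension $Q$. We determine how these two numbers are related to the topology of the space, measured by its Nagata dimension $n$. For non-integer $Q$, an Ahlfors $Q$-regular PI space with dimensions $d$ and $n$ exists if and only if $d\le n<Q$ or $n<d<Q-1$. In particular, there are PI spaces of arbitrarily large analytic dimension all of whose tangent cones are one-dimensional. If $Q<d+1$, on the other hand, then $n=d$.

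\vspace{4pt}
\noindent\textsc{Keywords:} Poincar\'e inequality, Lipschitz differentiability space, analytic dimension, Nagata dimension, Alberti representation.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Cheeger~\cite{Che99}, a doubling metric measure space with a Poincar\'e inequality (a \emph{PI space}) is covered, up to a null set, by charts in which Rademacher's theorem holds. The largest dimension of a chart is the \emph{analytic dimension} of the space. Its definition involves only Lipschitz functions and null sets, and a basic problem is to understand what it says about the shape of the space.

Cheeger conjectured that a $d$-dimensional chart pushes the measure forward to an absolutely continuous measure on $\R^d$. De~Philippis, Marchese and Rindler~\cite{DMR17} proved this, building on~\cite{Bat15,DR16}. Hence the analytic dimension never exceeds the Hausdorff dimension.

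The corresponding question about topology was raised by Kleiner and Schioppa~\cite{KS17}. Topological dimension itself is too crude for this purpose. The carpets of positive area in~\cite{MTW13} are one-dimensional and have analytic dimension two, but their holes disappear under blow-up at almost every point. The appropriate invariant is the \emph{Nagata dimension}~\cite{LS05}, the scale-invariant form of covering dimension, which also controls all tangent cones.

The two dimensions agree for Euclidean spaces and for the examples of Laakso~\cite{Laa00} and of Cheeger and Kleiner~\cite{CK15}. The analytic dimension is the smaller one in non-abelian Carnot groups, and in the spaces of~\cite{KS17}, where it equals one while the topological dimension is arbitrary. Several theorems suggest that it might never be the larger one. It is bounded by the Assouad dimension (Schioppa~\cite{Sch16}) and by the Lipschitz dimension (David~\cite{Dav21}), both of which dominate the Nagata dimension, and it is at most two if the blow-ups are topological planes (David and Kleiner~\cite{DK19}). As far as we know, no PI space with analytic dimension larger than its Nagata dimension has been found before.

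We show that such spaces exist, and we locate the threshold in Hausdorff dimension at which they appear. This leads to a full list of the relations between the three dimensions; see Section~\ref{sc:setup} for the definitions.

\begin{theorem}\label{thm:main}
Let $d,n\ge1$ be integers and let $Q>1$ be a real number that is not an integer. There is a compact Ahlfors $Q$-regular PI space of analytic dimension $d$ and Nagata dimension $n$ if and only if
\begin{equation}\label{eq:range}
  d\le n<Q\qquad\text{or}\qquad n<d<Q-1 .
\end{equation}
\end{theorem}

Both directions hold in a stronger form. The obstruction is a topological counterpart of Cheeger's conjecture, and it does not require a Poincar\'e inequality.

\begin{theorem}\label{thm:rigid}
Let $(X,\rho,\mu)$ be a Lipschitz differentiability space with a $d$-chart $(U,\phi)$ of positive measure. Assume that for some $Q<d+1$ and $\kappa>0$,
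\begin{equation}\label{eq:doubling}
  \mu(B(x,r))\ge\kappa\,(r/R)^Q\mu(B(x,R))\qquad\text{for all $x\in X$ and $0<r\le R$.}
\end{equation}
Then at $\mu$-almost every point of $U$ every tangent cone has topological dimension $d$, and $X$ has Nagata dimension $d$.
\end{theorem}

\begin{theorem}\label{thm:examples}
Let the integers $d,n\ge1$ and the real number $Q$ satisfy~\eqref{eq:range}. Then there is a compact Ahlfors $Q$-regular space with a $(1,1)$-Poincar\'e inequality in which every chart of positive measure has dimension $d$, and whose topological and Nagata dimensions equal $n$.
\end{theorem}

The principal case of Theorem~\ref{thm:examples} is $n=1<d$. There the space is uniformly one-dimensional at all scales, and yet its measure has $d$ independent Alberti representations. Its charts come from a Lipschitz quotient map onto the $d$-torus. This is a quantitative analogue of the classical dimension-raising open maps defined on curves, see~\cite{Wil72}.

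The space is a limit of graphs, each carrying $d$ permutations that play the role of coordinate flows. To pass to the next graph we replace every vertex by a stack of new vertices, whose height depends on a point of the torus. As this point moves, mass is pumped between the stacks through a one-dimensional network of ducts. The pumping has holonomy, and it is this that allows $d$ independent motions without any two-dimensional piece. The holonomy could also create shortcuts that collapse the metric. It does not if the ducts are long enough, and this is the condition $Q>d+1$. For $d\le n$ we use identifications in the manner of~\cite{Laa00,KS17}; the only new point there is that all $Q>n$ are reached.

Our results also decide all integer values of $Q$ except the borderline cases $n<d=Q-1$ and $d<n=Q$, which we do not treat. Nor do we address the question in~\cite{KS17,DK19} about PI spaces that are topological manifolds.

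\section{Setup}\label{sc:setup}

\subsection{PI spaces and charts}
A metric measure space $(X,\rho,\mu)$ is a complete separable metric space with a Radon measure that is positive and finite on balls. It is \emph{Ahlfors $Q$-regular} if $\mu(B(x,r))$ is comparable to $r^Q$ for $0<r\le\diam X$. For a Lipschitz function $f$ we put $\Lip f(x):=\limsup_{y\to x}|f(y)-f(x)|/\rho(x,y)$. The \emph{$(1,p)$-Poincar\'e inequality} asks for a constant $C$ such that
\[
  \frac1{\mu(B)}\int_B|f-f_B|\dd\mu\le Cr\Bigl(\frac1{\mu(CB)}\int_{CB}(\Lip f)^p\dd\mu\Bigr)^{1/p}
\]
for all Lipschitz $f$ and all balls $B$ of radius $r$, where $f_B$ is the mean of $f$ on $B$. For doubling measures this agrees with the definition in~\cite{HK98}, see~\cite{Kei03}. A PI space is a space with a doubling measure in which this inequality holds for some $p<\infty$.

A \emph{$d$-chart} is a Borel set $U$ together with a Lipschitz map $\phi\colon X\to\R^d$ such that, for every Lipschitz $f$ and $\mu$-almost every $x\in U$, there is a unique $df(x)\in\R^d$ with $\Lip(f-df(x)\cdot\phi)(x)=0$. A \emph{Lipschitz differentiability space} is one that is covered by countably many charts up to a null set. PI spaces are of this kind, with charts of bounded dimension~\cite{Che99}. Only charts of positive measure count for the analytic dimension.

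\subsection{Nagata dimension}
The Nagata dimension $\dim_NX$ is the least integer $n$ for which there is $C$ with the following property. For every $s>0$, the space is covered by $n+1$ families of sets of diameter at most $Cs$, such that distinct members of one family are at distance at least $s$. We write $\dim$ for the topological dimension, and we use the following facts from~\cite{LS05,LR15}.

\begin{theorem}\label{thm:nagata}
For every metric space, $\dim X\le\dim_NX$. Every tangent cone $Y$ of $X$ satisfies $\dim_NY\le\dim_NX$. Finally, $\dim_NX$ is at most the Assouad dimension of $X$; in particular, $\dim_NX\le Q$ if~\eqref{eq:doubling} holds.
\end{theorem}

\subsection{Blow-ups and Alberti representations}
Let $\mu$ be doubling and let $(U,\phi)$ be a $d$-chart. A \emph{blow-up} $(Y,\rho,\nu,\hat\phi,o)$ at $x\in U$ is a pointed measured Gromov--Hausdorff limit of
\[
  \bigl(X,\ \rho/r,\ \mu/\mu(B(x,r)),\ (\phi-\phi(x))/r,\ x\bigr)
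\]
along a sequence $r\to0$. The space $Y$ is proper, and every tangent cone at $x$ underlies some blow-up. Cheeger, Kleiner and Schioppa showed that the Alberti representations of $\mu$ blow up to decompositions of $\nu$ into full lines, see~\cite[Sections~1 and~7]{CKS16}.

\begin{theorem}\label{thm:lines}
Let $(X,\rho,\mu)$ be a Lipschitz differentiability space with $\mu$ doubling, and let $(U,\phi)$ be a $d$-chart. For $\mu$-almost every $x\in U$ there is a norm $\|\cdot\|_x$ on $\R^d$ such that, for every blow-up at $x$ and every $v\in\R^d\setminus\{0\}$,
\[
  \nu=\int\gamma_\#\mathcal L^1\dd\pi(\gamma),
\]
where $\pi$ is a measure concentrated on geodesic lines $\gamma\colon\R\to Y$ of speed $\|v\|_x$ with $(\hat\phi\circ\gamma)'\equiv v$.
\end{theorem}

On $\R^d$, on $\T^d:=\R^d/\Z^d$ and on their discrete versions we always use the maximum norm. The \emph{oscillation} of a map on a set is the diameter of the image.

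\section{Proof of the lower bound}

We first show that the fibers of a blown-up chart are uniformly disconnected. The measure then provides weights that turn the local pieces of the fibers into a $d$-dimensional cycle, as in the transfer argument for a finite branched covering.

A \emph{$\theta$-chain} is a finite sequence of points with consecutive distances at most $\theta$. The \emph{$\theta$-components} of a set are the classes of points that can be joined by $\theta$-chains within it.

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $(Y,\rho,\nu,\hat\phi,o)$ be a blow-up as in Theorem~\ref{thm:lines}. By Theorem~\ref{thm:nagata} we have $\dim Y\le\dim_NX\le Q<d+1$, so it suffices to prove $\dim Y\ge d$.

The measure $\nu$ inherits~\eqref{eq:doubling}. Theorem~\ref{thm:lines} gives $L\ge2$ such that, for all $v\in\{-1,0,1\}^d$, $s>0$ and Borel sets $A,A'\subset Y$,
\begin{equation}\label{eq:transport}
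\begin{aligned}
  &\nu(A)\le\nu(A')\quad\text{if $A'$ contains every $y'$ for which there is $y\in A$}\\
  &\text{with $\rho(y,y')\le Ls$ and $\hat\phi(y')=\hat\phi(y)+sv$.}
\end{aligned}
\end{equation}
Indeed, on each line of the representation, $\gamma(t)\in A$ implies $\gamma(t+s)\in A'$.

\proofstep{Step~1.}
We claim that for every cube $J\subset\R^d$ of side $\theta$, the $\theta$-components of $\hat\phi^{-1}(J)$ have diameter at most $C\theta$.

Suppose that a $\theta$-chain in $\hat\phi^{-1}(J)$ starts at $y$ and leaves $B(y,R)$, where $R\ge\theta$. Then there are $\gtrsim R/\theta$ disjoint balls of radius $\theta$ centered at points of the chain in $B(y,R)$. They lie in $A:=B(y,2R)\cap\hat\phi^{-1}(J')$, where $J'$ is a cube of side comparable to $\theta$. By~\eqref{eq:doubling},
\[
  \nu(A)\gtrsim(R/\theta)^{1-Q}\,\nu(B(y,R)).
\]
On the other hand, $J'$ has $\gtrsim(R/\theta)^d$ disjoint translates $J''$ by vectors of length $\lesssim R$. For each of them, $d$ applications of~\eqref{eq:transport} give $\nu(A)\le\nu(B(y,CR)\cap\hat\phi^{-1}(J''))$. Summing, we get $\nu(A)\lesssim(R/\theta)^{-d}\nu(B(y,R))$. Thus $(R/\theta)^{d+1-Q}\lesssim1$, which proves the claim.

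\proofstep{Step~2.}
Let $Z$ be the $4$-component of $o$ in $\hat\phi^{-1}([-2,2]^d)$. By Step~1 it is a compact neighborhood of $o$. Let $1/\delta$ be a large integer and put $\theta:=L\delta\le4$. Triangulate $I:=[-1,1]^d$ by subdividing the cubes of $\delta\Z^d$ without adding vertices. For a vertex $a$ and a simplex $\sigma$ put
\[
  A_a:=Z\cap\hat\phi^{-1}\bigl(a+[-\delta/2,\delta/2)^d\bigr),\qquad A_\sigma:=\bigcup_{a\text{ vertex of }\sigma}A_a .
\]
The set $A_\sigma$ has finitely many $\theta$-components. They have diameter $\lesssim\delta$ by Step~1. For such a component $S$, the number
\[
  m(\sigma,S):=\nu(S\cap A_a)
\]
does not depend on the vertex $a$ of $\sigma$. To see this, apply~\eqref{eq:transport} to $S\cap A_a$ and $S\cap A_b$ with $s=\delta$ and $sv=b-a$. In particular, $\nu(A_a)=\nu(A_0)=:m_0>0$ for all $a$.

Order the pairs $(\sigma,S)$ by inclusion in both entries, and let $P$ be the simplicial complex whose simplices are the totally ordered sets of pairs. Consider a full flag $\sigma_0\subset\dots\subset\sigma_d$ and a component $S_0$ of $A_{\sigma_0}$, and let $S_k$ be the component of $A_{\sigma_k}$ containing $S_0$. Summing over all these choices, define the real $d$-chain
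\[
  T:=\sum\pm\,m(\sigma_0,S_0)\,\bigl[(\sigma_0,S_0),\dots,(\sigma_d,S_d)\bigr],
\]
where the sign is that of the flag in the oriented barycentric subdivision of $I$.

We compute $\partial T$. The faces that omit the $k$th vertex, $0<k<d$, cancel in pairs, because there are two choices of $\sigma_k$ and they have opposite signs. The same holds for $k=d$ unless $\sigma_{d-1}\subset\partial I$. For $k=0$, each endpoint $a$ of $\sigma_1$ contributes the coefficient
\[
  \pm\sum_{S_0\subset S_1\cap A_a}m(a,S_0)=\pm\,m(\sigma_1,S_1),
\]
and again the two signs are opposite. So $\partial T$ involves only pairs $(\sigma,S)$ with $\sigma\subset\partial I$.

Let $\Phi\colon P\to I$ be the simplicial map sending $(\sigma,S)$ to the barycenter of $\sigma$. Then $\Phi_\#T$ is $m_0$ times the fundamental chain of $I$. Hence $\Phi_\#\partial T$ is non-zero in $H_{d-1}(\R^d\setminus\{0\};\R)$.

\proofstep{Step~3.}
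Assume that $\dim Y<d$. By~\cite[Theorem~VI.1]{HW41} there is a continuous map $\psi\colon Z\to\R^d\setminus\{0\}$ with $|\psi-\hat\phi|<1/4$. It does not depend on $\delta$. Define $\Psi\colon P\to\R^d$ by sending $(\sigma,S)$ to a point of $\psi(S)$ and extending affinely.

The map $\psi$ is uniformly continuous and bounded away from zero, and the components have diameter $\lesssim\delta$. For small $\delta$ it follows that $\Psi$ omits $0$ and that $|\Psi-\Phi|<1/2$. Since $|\Phi|=1$ on the support of $\partial T$, the linear homotopy shows that $\Phi_\#\partial T$ is homologous to $\partial\Psi_\#T$ in $\R^d\setminus\{0\}$. This contradicts Step~2.
\end{proof}

\section{Towers of graphs}\label{sc:towers}

All our examples are limits of finite graphs, and in this section we isolate the properties that are needed. Unlike in~\cite{CK15}, the maps between consecutive graphs need not send edges to edges or to points.

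Fix $d$, $n$, $Q$ and constants $C_0\ge1$ and $0<c\le1/8$. Let $K$ be an integer that is large in terms of these, and put $\mathcal Z_j:=(\Z/K^j\Z)^d$. For each $j\ge1$ we consider the following data:
\begin{itemize}
\item a finite set $V_j$ and a map $\phi_j\colon V_j\to\mathcal Z_j$; we say that $v$ lies \emph{over} $\phi_j(v)$;
\item permutations $\sigma_1,\dots,\sigma_d$ of $V_j$ with $\phi_j(\sigma_iv)=\phi_j(v)+e_i$, which need not commute;
\item a graph $G_j$ on $V_j$, whose edges are all the pairs $\{v,\sigma_iv\}$ and possibly some \emph{vertical} edges, joining vertices over the same point;
\item a map $V_{j+1}\to V_j$ assigning to each vertex its \emph{parent}.
\end{itemize}
We speak accordingly of children, ancestors and descendants, and $\dist$ denotes graph distance. For $l\ge j$, a set or path in $G_l$ is \emph{$j$-small} if its ancestors in $V_j$ are at mutual distance at most $C_0$. For $v\in V_j$ and $l\ge j$ put
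\[
  z_l(v):=K^{l-j}\phi_j(v),\qquad I_l(v):=\{a\in\mathcal Z_l:|a-z_l(v)|\le K^{l-j-1}\}.
\]
For $a\in I_l(v)$ let $F(v,a)\subset V_l$ be the set of descendants of $v$ over $a$. The children of $v$ over $z_{j+1}(v)$ are called \emph{central}.

In this section, implicit constants may depend on $K$ but not on the levels $j,l$.

\begin{definition}
These data form a \emph{tower} if the following conditions hold.
\begin{enumerate}
\item[(T1)] The graph $G_1$ is connected, the degrees are uniformly bounded, and $\#V_j\approx K^{jQ}$. All $v\in V_j$ have the same number of children. The children of $v$ are at mutual distance $\lesssim1$ and lie over points within $K$ of $z_{j+1}(v)$.
\item[(T2)] For $v\in V_j$, $l\ge j$ and $a\in I_l(v)$, we have $\#F(v,a)=K^{-d(l-j)}\#V_l/\#V_j$, and:
\begin{enumerate}
\item[(a)] $\sigma_iF(v,a)=F(v,a+e_i)$ if $a+e_i\in I_l(v)$;
\item[(b)] $\sigma_i^{K^{l-j}}F(v,a)=F(\sigma_iv,a+K^{l-j}e_i)$;
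\item[(c)] if $\{v,v'\}$ is a vertical edge and $a$ has the same first coordinate as $z_l(v)$, then there is a perfect matching of $F(v,a)$ with $F(v',a)$ by edges;
\item[(d)] if $l>j$ and $|a-z_l(v)|\le K^{l-j-2}$, then $F(v,a)$ is the union of the sets $F(w,a)$ over the central children $w$ of $v$.
\end{enumerate}
\item[(T3)] Every path in $G_{j+1}$ of length at most $2C_0K$ on which $\phi_{j+1}$ has oscillation at most $2cK$ is $j$-small.
\item[(T4)] There is a map $g_j\colon V_{j+1}\to\T^n$ that changes by at most $C_0/K$ along each edge, such that every path on which $g_j$ has oscillation at most $1/4$ is $j$-small.
\end{enumerate}
\end{definition}

Let $\Omega$ be the inverse limit of the sets $V_j$, with its uniform probability measure. For $x=(x_j)$ and $y=(y_j)$ in $\Omega$ put
\[
  \rho(x,y):=\limsup_{l\to\infty}K^{-l}\dist(x_l,y_l).
\]
The \emph{limit} $(X,\rho,\mu)$ of the tower is obtained by identifying points at distance zero and pushing the measure forward. The \emph{cell} of $v\in V_j$ is the image of $\{x:x_j=v\}$ in $X$, and $[v]$ denotes a chosen point of this cell.

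\begin{proposition}\label{prop:tower}
The limit of a tower is compact, Ahlfors $Q$-regular, and satisfies a $(1,1)$-Poincar\'e inequality. All its charts of positive measure have dimension $d$, and $\dim_NX\le n$.
\end{proposition}

We begin with the metric. By (T1), the ancestor $x_j\in V_j$ of a vertex $x\in V_l$ satisfies
\begin{equation}\label{eq:ancestor}
  |\phi_j(x_j)-K^{j-l}\phi_l(x)|\le2 .
\end{equation}

\begin{lemma}\label{lem:short}
A path in $G_l$ is $j$-small in each of the following cases:
\begin{enumerate}[(i)]
\item $l\ge j$ and its length is at most $\max\{1,cK^{l-j}\}$;
\item for some $m\ge1$ with $l>j+m$, its length is at most $2^{m-1}cK^{l-j}$ and the oscillation of $\phi_l$ on it is at most $cK^{l-j-m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a concatenation of at most $2K$ paths that are $(j+1)$-small, and assume that $\phi_l$ has oscillation at most $cK^{l-j}$ on it. The ancestors in $V_{j+1}$ of any two of its vertices are joined by a path of length at most $2C_0K$. By~\eqref{eq:ancestor}, the oscillation of $\phi_{j+1}$ on this path is at most $cK+4+2C_0\le2cK$. By (T3), the concatenation is $j$-small.

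Now (i) follows by downward induction on $j$. The case $j=l$ is trivial. For $j<l$, cut the path into at most $2K$ pieces of length at most $\max\{1,cK^{l-j-1}\}$. For (ii), cut the path into at most $(2K)^m$ pieces of length at most $cK^{l-j-m}$. These are $(j+m)$-small by (i), and we apply the first paragraph $m$ times.
\end{proof}

\begin{lemma}\label{lem:metric}
For $x,y\in\Omega$ and $j\ge1$ we have $\rho(x,y)\lesssim K^{-j}(1+\dist(x_j,y_j))$. If $\rho(x,y)<cK^{-j}$, then $\dist(x_j,y_j)\le C_0$.
\end{lemma}

\begin{proof}
The second assertion follows from Lemma~\ref{lem:short}(i). For the first, fix $l$ and write $F(v):=F(v,z_l(v))$. If $v,v'$ are adjacent in $G_j$, then every vertex of $F(v)$ is within $K^{l-j}$ of $F(v')$, by (T2)(b),(c).

Let $w$ be a child of $v$. By (T2)(d), every vertex of $F(v)$ lies in $F(w')$ for a central child $w'$. Since $\dist(w,w')\lesssim1$, this vertex is at distance $\lesssim K^{l-j}$ from $F(w)$. We repeat this along the ancestors of an arbitrary descendant $u\in V_l$ of $v$ and sum a geometric series. As $F(u)=\{u\}$, every vertex of $F(v)$ is at distance $\lesssim K^{l-j}$ from $u$. Hence $\dist(x_l,y_l)\lesssim K^{l-j}(1+\dist(x_j,y_j))$.
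\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tower}]
By Lemma~\ref{lem:metric}, the map $\Omega\to X$ is continuous, so $X$ is compact. The same lemma shows that a ball of radius $CK^{-j}$ contains a cell of level $j$, and that a ball of radius $cK^{-j}$ meets boundedly many of them. Since $\#V_j\approx K^{jQ}$, the measure is Ahlfors $Q$-regular.

\proofstep{Step~1: the Poincar\'e inequality.}
Let $f$ be $1$-Lipschitz and fix a large $l$. For $u\in V_l$ write $f(u):=f([u])$, and define a measure on $X$ by
\[
  \eta_l:=\frac{K^l}{\#V_l}\sum_{u\in V_l}\sum_{i=1}^d|f(\sigma_iu)-f(u)|\,\delta_{[u]} .
\]
For $v\in V_j$ with $j\le l$, let $f_v(a)$ be the mean of $f$ on $F(v,a)$, and let $\bar f_v$ be the mean of $f_v$ on $I_l(v)$. We claim that if $v'$ is a neighbor of $v$, or if $j<l$ and $v'$ is a child of $v$, then
\begin{equation}\label{eq:onestep}
  |\bar f_v-\bar f_{v'}|\lesssim E(v)+K^{-l},\qquad E(v):=K^{-j}\,\#V_j\;\eta_l\bigl(B([v],CK^{-j})\bigr).
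\end{equation}

The union of the sets $F(v,a)$, $a\in I_l(v)$, has $\approx\#V_l/\#V_j$ elements. If $v'=\sigma_iv$, then $\sigma_i^{K^{l-j}}$ maps it onto the corresponding set for $v'$. Each of the $K^{l-j}$ applications of $\sigma_i$ is injective and takes place in $B([v],CK^{-j})$, so it changes the mean of $f$ by $\lesssim K^{j-l}E(v)$. This proves~\eqref{eq:onestep} for non-vertical edges.

By (T2)(a), the mean of $|f_v(a+e_i)-f_v(a)|$ over the edges of the box $I_l(v)$ is $\lesssim K^{j-l}E(v)$. Summing along coordinate lines, we see that $\bar f_v$ differs by $\lesssim E(v)$ from each of the following two numbers:
\begin{itemize}
\item the mean of $f_v$ on the slice of $I_l(v)$ through $z_l(v)$ orthogonal to $e_1$;
\item the mean of $f_v$ on the smaller box $\{|a-z_l(v)|\le K^{l-j-2}\}$.
\end{itemize}
If $\{v,v'\}$ is vertical, then by (T2)(c) the slice means for $v$ and $v'$ differ by $\lesssim K^{-l}$. This gives~\eqref{eq:onestep} for vertical edges. By (T2)(d), the mean on the smaller box is the average of $\bar f_w$ over the central children $w$. All children are at bounded distance from each other, so the estimate for neighbors at level $j+1$ gives~\eqref{eq:onestep} for children, with a larger $C$.

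Let $B$ be a ball of radius $r\le\diam X$, and choose $j$ with $K^{-j}\approx r$ such that the cells of level $j$ meeting $B$ belong to vertices at bounded distance from one vertex $v$. For $x$ in the preimage of $B$ in $\Omega$, we telescope $f(x)-\bar f_v$ along $x_j,x_{j+1},\dots,x_l$ and integrate. At each level the balls in~\eqref{eq:onestep} have bounded overlap, so
\[
  \int_B|f-\bar f_v|\dd\mu\lesssim\sum_{k=j}^lK^{-k}\eta_l(CB)+lK^{-l}\lesssim r\,\eta_l(CB)+lK^{-l}.
\]
If $y$ is in the cell of $u\in V_l$, then $|f(\sigma_iu)-f(u)|\le2\sup_{B(y,CK^{-l})}|f-f(y)|$. By the reverse Fatou lemma, $\limsup_l\eta_l(CB)\lesssim\int_{2CB}\Lip f\dd\mu$. Replacing $\bar f_v$ by $f_B$ costs a factor $2$, and letting $l\to\infty$ gives the $(1,1)$-Poincar\'e inequality.

\proofstep{Step~2: the analytic dimension.}
The map $\phi(x):=\lim_lK^{-l}\phi_l(x_l)$ from $X$ to $\T^d$ is $1$-Lipschitz. Given $x$, $i$ and $s\in\R$, let $y$ be a limit point of the points $[\sigma_i^{\lfloor sK^l\rfloor}x_l]$. Then $\phi(y)=\phi(x)+se_i$ and $\rho(x,y)\lesssim|s|$, so $\phi$ is a Lipschitz quotient map. Lifting $\phi$ locally to $\R^d$, we get $\Lip(\lambda\cdot\phi)>0$ everywhere for all $\lambda\ne0$. Hence at almost every point $x$ of a $d'$-chart the differential $d\phi(x)\colon\R^{d'}\to\R^d$ is onto. If the chart has positive measure, then $d'\ge d$.

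Suppose that $d'>d$. Apply Theorem~\ref{thm:lines} at a typical point $x$ of the chart, with $v\in\ker d\phi(x)$. We obtain a geodesic line in a blow-up on which the blow-up of $\phi$ is constant. Hence for every integer $k$ there are arbitrarily small $r>0$ and points $y^0,\dots,y^k\in X$ with
\[
  \rho(y^{i-1},y^i)<2r/k,\qquad|\phi(y^i)-\phi(y^0)|<r/k,\qquad\rho(y^0,y^k)>r/2 .
\]
For large $l$ this gives a path in $G_l$ from $y^0_l$ to $y^k_l$ of length at most $2rK^l$, on which $\phi_l$ has oscillation at most $10rK^l/k$.

By Lemma~\ref{lem:metric} there is $j$ with $K^{-j}\approx r$ for which this path is not $j$-small. Choose $m$ with $2^{m-1}cK^{-j}\ge2r$, and then $k$ with $10r/k\le cK^{-j-m}$. Both can be chosen independently of $r$. We have reached a contradiction with Lemma~\ref{lem:short}(ii), so $d'=d$.

\proofstep{Step~3: the Nagata dimension.}
Cover $\T^n$ by $n+1$ families of sets of diameter at most $1/8$, such that distinct members of one family are at distance at least $c_n>0$. We may assume that $C_0^2/K<\min\{c_n,1/16\}$. For each set $A$ of the cover, split $g_j^{-1}(A)$ into its $C_0$-components for the graph distance.

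Two vertices of one component are joined by a path on which $g_j$ has oscillation at most $1/4$. By (T4) the component is $j$-small, so the union of its cells has diameter $\lesssim K^{-j}$. Distinct components arising from the same family are at graph distance greater than $C_0$. By Lemma~\ref{lem:metric} their cells are at distance at least $cK^{-j-1}$. Since $j$ is arbitrary, $\dim_NX\le n$.
\end{proof}

\section{Construction of the examples}

\subsection{Stacks and ducts}
The following lemma is the main construction.

\begin{lemma}\label{lem:ducts}
If $n<d<Q-1$, then there is a tower whose limit has topological dimension at least $n$.
\end{lemma}

\begin{proof}
Until the last step we assume $n=1$, so that $d\ge2$. There will be no vertical edges. The constants in $O(\cdot)$ depend only on $d$. We choose first $C_0\ge2d$, then $c$, and then $K$.

Take integers $\Lambda_j$ within a factor $2$ of $K^{Q-d}$ such that $\Lambda_1\cdots\Lambda_j\approx K^{j(Q-d)}$. Since $Q>d+1$, the ratios $\Lambda_j/K$ are as large as we wish. Let $V_1:=\mathcal Z_1$, with $\sigma_i$ the translation by $e_i$. We now construct level $j+1$ from level $j$, writing $\Lambda:=\Lambda_j$.

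\proofstep{Step~1: stacks.}
Fix smooth functions $\chi,\omega\ge0$ on $\R^d$ such that the integer translates of each sum to one. We require that $\{\chi>0\}=(-3/4,3/4)^d$ and that $\omega$ is supported in $(-3/5,3/5)^d$. For $p\in\mathcal Z_j$ and $a\in\mathcal Z_{j+1}$ put $\omega_p(a):=\omega(a/K-p)$, using the representative of $a/K-p$ closest to $0$. Round each number $\Lambda\chi(a/K-p)$ up or down to an integer $h_p(a)$, depending only on $a-Kp$, in such a way that $\sum_ph_p(a)=\Lambda$. Integers are always left unchanged by rounding. Define
\[
  V_{j+1}:=\{(w,a,s):w\in V_j,\ a\in\mathcal Z_{j+1},\ s\in\Z,\ 1\le s\le h_{\phi_j(w)}(a)\}.
\]
The vertex $(w,a,s)$ lies over $a$ and has parent $w$. We say that it has \emph{height} $s$ in the \emph{stack} of $w$. Each $w$ has $K^d\Lambda$ children, of which $\Lambda$ are central.

Enumerate the non-zero elements of $\{-1,0,1\}^d$ as $\delta^1,\dots,\delta^N$, and put
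\[
  w^k:=\sigma_d^{\delta^k_d}\cdots\sigma_1^{\delta^k_1}w .
\]
The map $w\mapsto w^k$ is a bijection from the vertices over $p$ to those over $p+\delta^k$. Let $M:=\lfloor c_1\Lambda\rfloor$, where $c_1=c_1(d)>0$ is so small that $h_p(a)\ge(N+1)M$ whenever $|a/K-p|\le2/3$.

We call the height $kM$ in the stack of $w$ its $k$th \emph{port}, and we think of it as connected to the bottom of the stack of $w^k$. The \emph{junction} of $v\in V_j$ consists of the bottom (height $0$) of the stack of $v$ and, for each $k$, the $k$th port of the unique $w$ with $w^k=v$.

\proofstep{Step~2: the permutations.}
Fix $a$ and $i$. We define $\sigma_i$ as a bijection from the vertices over $a$ to those over $a+e_i$. Put $\Delta_p:=h_p(a+e_i)-h_p(a)$, so that $\sum_p\Delta_p=0$. The real numbers $m_{pq}:=\omega_p(a)\Delta_q$, for $p\ne q$, satisfy
\begin{equation}\label{eq:balance}
  \sum_{q\ne p}m_{qp}-\sum_{q\ne p}m_{pq}=\Delta_p ,
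\end{equation}
since the left-hand side equals $(1-\omega_p(a))\Delta_p+\omega_p(a)\Delta_p$. This is a flow with integer divergence. By the integrality theorem for flows, we can round each $m_{pq}$ up or down so that~\eqref{eq:balance} remains true. From now on $m_{pq}$ denotes the rounded value. Then $m_{pq}=O(\Lambda/K)$, and
\begin{equation}\label{eq:support}
  m_{pq}\ne0\quad\Longrightarrow\quad|a/K-p|<3/5\ \text{ and }\ |a/K-q|<3/4+1/K .
\end{equation}
In that case $q=p+\delta^k$ for some $k$.

Let $w$ lie over $p$. Its $k$th port is \emph{open} if $m_{p,p+\delta^k}\ne0$; this number is the amount that leaves the stack through the port. By~\eqref{eq:support}, a stack with an open port has height at least $(N+1)M$ over both $a$ and $a+e_i$. Put
\[
  t_k:=\sum_{q\ne p}m_{qp}-\sum_{k'=1}^km_{p,p+\delta^{k'}},\qquad k=0,\dots,N,
\]
so that $t_N=\Delta_p$. Let $T=O(\Lambda/K)$ be a positive integer that bounds all $|t_k|$. For large $K$ we have $T<M/100$.

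Call $(w,a,s)$ \emph{regular} if $s>T$ and $|s-kM|>T$ for every open port $k$. For a regular vertex define
\begin{equation}\label{eq:shift}
  \sigma_i(w,a,s):=(w,a+e_i,s+t_k),\qquad k:=\min\{\lfloor s/M\rfloor,N\}.
\end{equation}
The shift is constant between consecutive open ports, and it takes no regular vertex past an open port or the bottom. Above the last open port, or in the whole stack if none is open, it equals $\Delta_p$ and thus takes the top to the top. So~\eqref{eq:shift} is well defined and injective.

The vertices that remain unmatched, over $a$ or over $a+e_i$, lie within $2T$ of a bottom or of an open port. At the bottom of a stack, the number of those over $a+e_i$ minus the number of those over $a$ equals $t_0$. (This includes a stack of height at most $T$, which has no open port, so that $t_0=\Delta_p$.) At an open port $k$ the difference is $t_k-t_{k-1}=-m_{p,p+\delta^k}$. For the junction of a vertex over $q$, these differences add up to
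\[
  \sum_{p\ne q}m_{pq}-\sum_{p\ne q}m_{pq}=0 .
\]
We may therefore complete $\sigma_i$ by a bijection between the unmatched vertices of each junction. If the junction has no open port, we take the bijection that preserves heights.

Over the box $|a-Kp|\le K/5$ all the numbers $m$ vanish, so the $\sigma_i$ preserve both $w$ and $s$. We make one last change there. On the step starting at $a=Kp$ we let $\sigma_1$ also exchange the heights $1\leftrightarrow2$, $3\leftrightarrow4,\dots$, and on the step starting at $a=Kp+2e_2$ the heights $2\leftrightarrow3$, $4\leftrightarrow5,\dots$ By going around unit squares next to these two steps, we see that the central children of each vertex are at mutual distance $O(\Lambda)$.

\proofstep{Step~3: proof of (T1) and (T2).}
Suppose that an edge of $G_{j+1}$ with an endpoint over $a$ joins different stacks. Then both meet the junction of some $v$, through an open port or through the bottom. The word defining $w^k$ gives a path from $w$ to $w^k$ over the box spanned by $\phi_j(w)$ and $\phi_j(w^k)$. By~\eqref{eq:support}, the two parents are thus joined by a path of length at most $2d$ that lies over points within distance $1$ of $a/K$. By induction on $l$ we obtain:
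\begin{equation}\label{eq:shadow}
\begin{aligned}
  &\text{if $u,u'$ are adjacent in $G_l$, $l>j$, then their ancestors in $V_{j+1}$ are}\\
  &\text{joined by a path over points within distance $2$ of $K^{j+1-l}\phi_l(u)$.}
\end{aligned}
\end{equation}

Let $v\in V_j$ lie over $p$. Over the $3$-neighborhood of $Kp$, every vertex has its parent over $p$, and no edge changes the parent. With~\eqref{eq:shadow} this gives (T2)(a). The same observation one level further down, together with~\eqref{eq:ancestor}, gives (T2)(d). From (a) and (d) we get $\#F(v,a)=\Lambda_j\cdots\Lambda_{l-1}$ by induction, which is the required value.

Over the $3$-neighborhood of the segment from $Kp$ to $K(p+e_i)$, the functions $h_q$ and $\omega_q$ vanish unless $q\in\{p,p+e_i\}$. So the only ports that can be open there lead from a vertex $w$ over $p$ to $\sigma_iw$, or from $\sigma_iw$ back to $w$. Hence every edge over this neighborhood preserves the property of having a parent in $\{v,\sigma_iv\}$.

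Now let $u\in F(v,a)$. By~\eqref{eq:shadow}, the vertices $\sigma_i^tu$, $0\le t\le K^{l-j}$, all descend from $v$ or from $\sigma_iv$. The last one descends from $\sigma_iv$, because $h_p$ vanishes near $K(p+e_i)$. Comparing cardinalities gives (T2)(b). Condition (T2)(c) is void.

In (T1) only the distance between children remains to be checked. From any child of $v$, at most $dK$ steps lead to a vertex over $Kp$. This is a central child of some $v'$ with $\dist(v,v')\le2d^2K$. By (T2)(b) with $l=j+1$, a bounded number of further steps leads to a central child of $v$. We conclude by the end of Step~2.

\proofstep{Step~4: proof of (T3) and (T4).}
A \emph{duct} is a set
\[
  \{(w,a,s)\in V_{j+1}:(k+\tfrac13)M<s<(k+\tfrac23)M\}
\]
with $w$ and $0\le k<N$ fixed. We assign each vertex outside the ducts to the junction of the nearest port or bottom in its stack. An edge either joins two vertices assigned to the same junction, or stays in one stack and changes the height by at most $T$.

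Consider a path that crosses no duct from one end to the other. It stays within the vertices assigned to the junction of a single $v$ and the ducts adjoining this junction. All its parents are then within distance $d$ of $v$, so it is $j$-small. It remains to show that the paths in (T3) and (T4) cross no duct.

For (T4), put $g_j(w,a,s):=\min\{s/M,N\}\bmod1$. Along an edge $g_j$ changes by at most $4T/M=O(1/K)$, and this determines $C_0$. A path that crosses a duct has $g_j$-oscillation greater than $1/4$.

For (T3), consider a path within one duct of a vertex over $p$. By~\eqref{eq:shift} and the definition of $t_k$, a step from $a$ to $a\pm e_i$ changes the height by
\[
  \pm\frac\Lambda K\,\tau_i(a/K-p)+O\Bigl(1+\frac\Lambda{K^2}\Bigr).
\]
Here $\tau_i$ is a signed sum of boundedly many products of translates of $\omega$ and $\partial_i\chi$, so $\tau_i$ and $\nabla\tau_i$ are $O(1)$. The error includes the roundings and the exchanges at the end of Step~2.

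Assume that the path has length at most $2C_0K$ and that $a$ oscillates by at most $2cK$. We freeze $\tau=(\tau_1,\dots,\tau_d)$ at the initial point, at the cost of $O(c\Lambda/K)$ per step. The frozen terms telescope to $\Lambda/K$ times the scalar product of $\tau$ with the total displacement of $a$. The total change of height is therefore
\begin{equation}\label{eq:drift}
  O(c\Lambda)+2C_0K\cdot O\Bigl(1+\frac{c\Lambda}K\Bigr)=O(C_0c\Lambda+C_0K).
\end{equation}
This is less than $M/4$ if $c$ is small and $\Lambda/K$ is large. A crossing contains a subpath within the duct along which the height changes by at least $M/3-2T>M/4$. This proves (T3).

\proofstep{Step~5: general $n$.}
Perform the construction above with $d':=d-n+1\ge2$ and $Q':=Q-n+1>d'+1$, taking $C_0\ge2d$, and let $X'$ be the limit. Multiply each graph by the grid $(\Z/K^j\Z)^{n-1}$, in which the parent of $b$ is $\lfloor b/K+1/2\rfloor$, coordinatewise. Append the coordinates $b/K\bmod1$ to $g_j$.

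Conditions (T1) and (T2) pass to the product. For a path as in (T3) or (T4), the parents are within $2d'$ of each other in the first factor by Step~4, and within $n-1$ in the second. So we have a tower, and its limit is homeomorphic to $X'\times\T^{n-1}$. The non-trivial PI space $X'$ is quasiconvex~\cite{Che99} and so contains an arc. Hence the limit contains an $n$-cube.
\end{proof}

\subsection{Vertical identifications}
In the remaining range the permutations commute, and the fibers are connected by identifications in the spirit of~\cite{Laa00,KS17}. The case $n=d$ below is a product of a Laakso-type space and a torus.

\begin{lemma}\label{lem:vertical}
If $d\le n<Q$, then there is a tower whose limit has topological dimension at least $n$.
\end{lemma}

\begin{proof}
Assume first that $m:=n-d\ge1$. Let $K$ be a large multiple of $3m+1$. Choose integers $\Lambda_j$ within a factor $2$ of $K^{(Q-d)/m}$ such that $L_j:=3\Lambda_1\cdots\Lambda_{j-1}\approx K^{j(Q-d)/m}$. Since $Q>n$, the ratios $\Lambda_j/K$ are large. Put
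\[
  W_j:=(\Z/L_j\Z)^m,\qquad V_j:=\mathcal Z_j\times W_j,\qquad\phi_j(a,z):=a,\qquad\sigma_i(a,z):=(a+e_i,z).
\]
The parent of $(a,z)\in V_{j+1}$ is $(\lfloor a/K+1/2\rfloor,\lfloor z/\Lambda_j\rfloor)$.

For $1\le i\le m$ and $r\in\{0,1,2\}$, the \emph{basic} involution of $W_j$ with these indices exchanges $z$ and $z+e_i$ whenever $z_i\equiv r\bmod3$. To each $b\in\Z/K^j\Z$ we assign an involution $\iota_b$ of $W_j$, as follows. The $3m$ non-zero residues of $b$ modulo $3m+1$ receive the $3m$ basic involutions. At level $j+1$, the point $b=Kp$ receives the \emph{lifted} involution
\[
  \iota_{Kp}(\Lambda_jz+s):=\Lambda_j\iota_p(z)+s,\qquad s\in\{0,\dots,\Lambda_j-1\}^m .
\]
All other points receive the identity. The vertical edges join $(a,z)$ to $(a,\iota_{a_1}z)$ whenever these differ.

The vertices $(a,z)$ and $(a,z+e_i)$ are at distance at most $6m+3$, which gives (T1). Condition (T2) is immediate from the product structure and the lifting rule.

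For (T4) put $\hat g(a,z):=(a/K,z/\Lambda_j)$ and $g_j:=\hat g\bmod\Z^n$. A lifted edge changes $\hat g$ by an integer vector, and any other edge changes it by at most $1/K$. Consider a path on which $g_j$ has oscillation at most $1/4$. To its vertices $u$ we can assign integer points $y(u)\in V_j$ such that all the differences $\hat g(u)-y(u)$ lie in one subset of $[-3/4,3/4]^n$ of diameter at most $1/4$. Then $y$ changes only along lifted edges. These all come from the same $\iota_p$, where $p$ is the first coordinate of $y$.

Up to a translation, $\iota_p$ exchanges the slabs $z_i\in[0,\ell)+3\ell\Z$ and $z_i\in[\ell,2\ell)+3\ell\Z$, for some $i$ and some integer $\ell$. So the only possible change of $y$ is that its coordinate $z_i$ passes between $t$ and $t+\ell$, with $t\in[0,\ell]+3\ell\Z$. The equivalence classes generated by these moves have at most three elements, so $y$ takes at most three values. The parent of $u$ is within a distance of $y(u)$ that depends only on $n$, and the endpoints of a lifted edge have adjacent parents. This proves (T4) with $C_0=C_0(n)$.

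On a path as in (T3), the oscillation of $g_j$ is at most $\max\{2c,2C_0K/\Lambda_j\}\le1/4$. So (T3) follows from (T4).

Finally, $(a_j,z_j)_j\mapsto\lim_j(a_j/K^j,z_j/L_j)$ is a continuous surjection $\Omega\to\T^n$. Two sequences with the same image are at bounded distance in every $G_j$, so $\Omega\to X$ factors through a continuous map $\T^n\to X$. This map is finite-to-one, by Lemma~\ref{lem:metric} and the bound on the degrees. Such a map does not lower dimension~\cite[Theorem~VI.7]{HW41}, so $\dim X\ge n$.

If $n=d$, we use the same construction with $m=1$ and $\Lambda_j$ within a factor $2$ of $K^{Q-d}$. At levels $j\ge2$ we omit from the basic involutions all exchanges between points with different parents. Conditions (T1) and (T2) hold as before. Take $g_j(a,z):=a/K\bmod\Z^d$. Along a path as in (T3) or (T4), the $W_j$-coordinate of the parent changes only through a single involution $\iota_p$, so the path is $j$-small. Fixing a point in the inverse limit of the $W_j$ embeds $\T^d$ in $X$.
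\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
Take the tower from Lemma~\ref{lem:ducts} or Lemma~\ref{lem:vertical}. By Proposition~\ref{prop:tower}, its limit is compact and Ahlfors $Q$-regular, satisfies a $(1,1)$-Poincar\'e inequality, and has charts of dimension $d$. Together with Theorem~\ref{thm:nagata} we also get $n\le\dim X\le\dim_NX\le n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition~\eqref{eq:range} is sufficient by Theorem~\ref{thm:examples}. Conversely, let $X$ be a compact Ahlfors $Q$-regular PI space with analytic dimension $d$ and Nagata dimension $n$. It satisfies~\eqref{eq:doubling}. We have $d\le Q$ by~\cite{DMR17} and $n\le Q$ by Theorem~\ref{thm:nagata}, and both inequalities are strict because $Q$ is not an integer. If $n<d$, then Theorem~\ref{thm:rigid} excludes $Q<d+1$, so $d<Q-1$.
\end{proof}

\end{document}
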